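\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\ve}{\varepsilon}
\newcommand{\SLR}{\mathrm{SL}(2,\RR)}
\newcommand{\den}{\operatorname{den}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}

\title[Sparse equidistribution in five variables]{Sparse equidistribution of horospherical orbits along quadrics in five or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

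\begin{abstract}
Let $G=\SLR^n$, let $\Gamma$ be a product of $n$ lattices in $\SLR$, and let $u(x)$, $x\in\RR^n$, be the standard horospherical subgroup. Let $F$ be a non-singular indefinite integral quadratic form in $n\geq5$ variables. We prove that $\{u(x)x_0:x\in\ZZ^n,\ F(x)=0\}$ equidistributes in $G/\Gamma$ whenever the full horospherical orbit of $x_0$ is dense. Vishe obtained this for $n\geq481$ and co-compact lattices. The proof rests on a cancellation theorem for arbitrary bounded weights on the coordinates of a quadric, in which the condition $n\geq5$ is sharp.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma_0$ be a lattice in $\SLR$ and let
$$u_0(t):=\begin{pmatrix}1&t\\0&1\end{pmatrix}.$$
By theorems of Furstenberg \cite{Fur} and of Dani and Smillie \cite{DS}, every non-periodic orbit of this flow equidistributes in $\SLR/\Gamma_0$. Far less is known when an orbit is sampled at a thin arithmetic set of times. Shah \cite{Shah} and Margulis \cite{Mar} asked about polynomial and prime times. For compact quotients, the work of Venkatesh \cite{Ven}, Tanis and Vishe \cite{TV}, and Flaminio, Forni and Tanis \cite{FFT} covers the times $m^{1+\delta}$ with $\delta<1/13$. See \cite{And} for recent density results.

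In a product of $n$ such quotients one can instead restrict an $n$-dimensional orbit to a hypersurface. Ubis \cite{Ubis} treated curved real submanifolds when $n$ is large. Vishe \cite{Vishe} then considered the integer points of a quadric, and proved equidistribution of every orbit for $n\geq481$ and $\Gamma=\Gamma_0^n$ with $\Gamma_0$ co-compact. He also recorded an argument of Ubis showing that five variables suffice for forms which split into three suitable blocks, such as diagonal forms.

Our setting is as follows. Let $\Gamma_1,\dots,\Gamma_n$ be lattices in $\SLR$, let $M_i=\SLR/\Gamma_i$, and let $M=M_1\times\dots\times M_n$, with invariant probability measure $\mu$. Put $u(x)=(u_0(x_1),\dots,u_0(x_n))$. Let $F(x)=x^tLx\in\ZZ[x_1,\dots,x_n]$, with $L$ symmetric and invertible, and let $|x|$ be the maximum norm. For $n\geq5$ the form $F$ has no local obstructions exactly when it is indefinite, and then \cite{Birch}
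\begin{equation}\label{eq:NF}
N_F(P):=\#\{x\in\ZZ^n:|x|<P,\ F(x)=0\}\sim C_FP^{n-2},\qquad C_F>0.
\end{equation}
We prove equidistribution in this whole range.

\begin{theorem}\label{thm:1}
Let $n\geq5$ and let $F$ be non-singular and indefinite. Let $x_0=(y_1,\dots,y_n)\in M$, where no $y_i$ is periodic under $u_0$. Then, for every bounded continuous function $f$ on $M$,
$$\lim_{P\to\infty}\frac1{N_F(P)}\sum_{\substack{x\in\ZZ^n,\ |x|<P\\F(x)=0}}f(u(x)x_0)=\int_Mf\,d\mu .$$
\end{theorem}

The condition on $x_0$ is clearly necessary, and it holds for every $x_0$ when the lattices are co-compact. Thus $481$ is replaced by $5$ for all forms, and co-compactness is removed. The formula \eqref{eq:NF} itself can fail for $n\leq4$. Two things are not achieved here. We obtain no rate of convergence, so the power saving of \cite[Theorem 1.2]{Vishe} is not superseded. We also leave open whether the conclusion holds for isotropic forms in three or four variables.

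The main tool is a purely arithmetic statement. A \emph{weight} is a collection $b=(b_P)_{P\geq1}$ of functions $b_P:\QQ\to\CC$ with $|b_P|\leq1$, supported on $\ZZ\cap(-P,P)$. We call $b$ \emph{aperiodic} if
$$\sum_{\substack{sP\leq m<tP\\ m\equiv r\bmod q}}b_P(m)=o(P)$$
for all fixed $q,r,s,t$. We call $b$ \emph{uniform} if its Gowers norm satisfies
$$\|b_P\|_{U^3}^8:=\sum_{m\in\ZZ,\ h\in\ZZ^3}\ \prod_{\iota\in\{0,1\}^3}J^{|\iota|}b_P(m+\iota\cdot h)=o(P^4),$$
where $J$ is complex conjugation and $|\iota|=\iota_1+\iota_2+\iota_3$. It is standard that uniform weights are aperiodic.

\begin{theorem}\label{thm:2}
Let $F$ be non-singular, let $n\geq5$, and let $a_1,\dots,a_n$ be weights. Suppose that $a_1$ is aperiodic. If $F$ is diagonal, suppose that $a_1$ is uniform. Then
$$\sum_{\substack{x\in\ZZ^n\\F(x)=0}}a_{1,P}(x_1)\cdots a_{n,P}(x_n)=o(P^{n-2}).$$
\end{theorem}

Nothing is assumed about $a_2,\dots,a_n$. The theorem is false for $n=3$ and $n=4$, and aperiodicity is not enough for diagonal forms; see Remark \ref{rk:sharp}.

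Sums of this kind have been studied mainly in connection with prime solutions of $F=0$. Liu \cite{Liu} treated generic forms in ten variables, Zhao \cite{Zhao} all non-singular forms in nine, and Green \cite{Green} generic forms in eight; see also \cite{Kow,PTZZ}. Green's minor arc estimates allow arbitrary bounded weights. To our knowledge, eight was the least number of variables in which this had been achieved for a generic form. In four variables, Guria, Sharma and Singh \cite{GSS} allow an arbitrary weight on one coordinate. These results are quantitative, whereas Theorem \ref{thm:2} says nothing about primes.

We now outline the method. The approach of \cite{Vishe} is to bound the full exponential sum attached to $F$. We first remove most of the weights by using rational isometries of $F$. Freezing $n-2$ coordinates leaves a conic, on which a one-dimensional group of isometries acts. A typical integer zero is carried to many other integer zeros by elements of this group of bounded height (Lemma \ref{lem:rec}). Bessel's inequality then discards the $n-2$ frozen weights and doubles the other two. This leaves four weights, evaluated at linear forms. Since $n\geq5$, we can usually freeze three of them and repeat, which leaves two. Three variables are now free of weights, and the circle method applies. Most of Section \ref{sec:4} deals with degenerate positions of the linear forms.

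Several ingredients have well-known sources. The use of Bessel's inequality is modelled on the orthogonality criterion of K\'atai \cite{Kat} and of Bourgain, Sarnak and Ziegler \cite{BSZ}, with isometries in place of dilations by primes. That criterion was applied to quadratic equations by Frantzikinakis and Host \cite{FH}. The split case of Lemma \ref{lem:rec} adapts Erd\H os's multiplication table argument \cite{Erd}. Lemma \ref{lem:sieve} is a simple instance of Bourgain's method for restriction estimates \cite{Bou}.

\section{Auxiliary results}\label{sec:2}

Throughout, $n\geq5$ and $F$ is indefinite, Theorem \ref{thm:2} being trivial for definite forms. Implied constants may depend on $F$ and on any fixed subspaces and test functions. Let $V=\QQ^n$ and $B(x,y)=x^tLy$. Orthogonality refers to $B$, and $\spn{\cdot}$ denotes linear span. A vector $v\neq0$, or the line it spans, is \emph{isotropic} if $F(v)=0$ and \emph{anisotropic} otherwise. A subspace on which $F$ vanishes has dimension at most $n/2$. In particular, $F$ does not vanish on any subspace of dimension $n-2$.

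\subsection{The limiting measure}
Let $\Ad=\RR\times\Ad_f$ be the adeles of $\QQ$. A \emph{test function} on a rational vector space $V'$ is a function $\phi\in C_c(V'\otimes\Ad)$. For $x\in V'$ we write $\phi_P(x)=\phi(x/P,x)$, where the first argument is the real component. Put
$$\cC=\{x\in V:F(x)=0\},\qquad X=\{\xi\in\Ad^n:F(\xi)=0\}.$$
Let $\omega=\omega_\infty\times\prod_p\omega_p$ be the product of the local density measures $d\xi/dF$. It is a Radon measure on $X$, invariant under the orthogonal group $\mathrm O_F(\Ad)$, and each factor gives hyperplanes measure zero. The circle method gives
\begin{equation}\label{eq:count}
\lim_{P\to\infty}P^{2-n}\sum_{x\in\cC}\phi_P(x)=\int_X\phi\,d\omega
\end{equation}
for every test function $\phi$ on $V$. Indeed, for the indicator function of a box times a congruence class this is the case of one quadratic form in \cite[Theorem 1.2]{BHB}. The general case follows by scaling and approximation.

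A \emph{family} is a collection $\Phi=(\Phi_P)_{P\geq1}$ of functions $\cC\to\CC$ bounded by $1$ in modulus. It is \emph{negligible} if
$$\sum_{x\in\cC}\phi_P(x)\Phi_P(x)=o(P^{n-2})$$
for every test function $\phi$. By \eqref{eq:count}, this estimate persists if $\phi$ is multiplied by the indicator function of a real box. We write $\Psi\perp\Phi$ if $\Psi\overline\Phi$ is negligible. If $A\subseteq V$ is a subspace, we say that $\Phi$ \emph{depends on $A$} if $\Phi_P(x)$ is determined by the numbers $B(v,x)$, $v\in A$. We write $\Psi\perp A$ if $\Psi\perp\Phi$ for every such $\Phi$.

The group $\mathrm O_F(\QQ)$ acts on families by $(\gamma\Phi)_P(x)=\Phi_P(\gamma^{-1}x)$. For a weight $b$ and $v\in V$, let $b[v]$ be the family $x\mapsto b_P(B(v,x))$. Then $\gamma(b[v])=b[\gamma v]$.

\subsection{The group attached to a plane}
Call a plane $W\subset V$ \emph{admissible} if $F$ does not vanish on it. To such a plane we attach a one-dimensional commutative algebraic subgroup $T_W$ of $\mathrm O_F$. If $W$ is non-degenerate, $T_W$ is $\mathrm{SO}(W)$, acting trivially on $W^\perp$. Otherwise $W=\spn{h,w}$ with $h\in W^\perp$ and $F(w)\neq0$, and $T_W$ is the additive group of Eichler transformations
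\begin{equation}\label{eq:eichler}
x\mapsto x+tB(x,h)w-tB(x,w)h-\tfrac12t^2F(w)B(x,h)h .
\end{equation}
In both cases $T_W$ preserves each isotropic line of $W$, and
\begin{equation}\label{eq:kerim}
\ker(\gamma-1)=W^\perp,\qquad(\gamma-1)V=W\qquad\text{for }\gamma\in T_W(\QQ)\setminus\{1\}.
\end{equation}
Hence $\gamma\mapsto\gamma v$ is injective when $v\notin W^\perp$. Also, a family depending on $W^\perp$ is invariant under $T_W(\QQ)$.

\begin{lemma}\label{lem:reg}
If $W\cap v^\perp$ is an anisotropic line, then $\gamma\mapsto B(v,\gamma v)$ is at most two-to-one on $T_W(\QQ)$.
\end{lemma}
\begin{proof}
If $W$ is non-degenerate, the projection $z$ of $v$ to $W$ is anisotropic, and $B(v,\gamma v)=F(v-z)+\frac12F(z)\operatorname{tr}(\gamma|_W)$. The trace determines $\gamma$ up to inversion. In the degenerate case $B(v,h)\neq0$, and \eqref{eq:eichler} gives $B(v,\gamma v)=F(v)-\frac12t^2F(w)B(v,h)^2$.
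\end{proof}

\subsection{A recurrence lemma}
\begin{lemma}\label{lem:rec}
Let $W$ be admissible, let $T=T_W(\QQ)$, and let $D\subseteq X$ be a Borel set. Then almost every $\xi\in D$ satisfies $\gamma\xi\in D$ for infinitely many $\gamma\in T$.
\end{lemma}
\begin{proof}
Suppose not. Then there are an integer $N$, a compact set $\cK\subset X$, and a set $D'\subseteq D\cap\cK$ of positive measure such that $\#\{\gamma\in T:\gamma\xi\in D'\}\leq N$ for all $\xi\in X$. For every Borel set $Y$ this gives
$$\omega(D'\cap TY)\leq\sum_{\gamma\in T}\omega(\gamma D'\cap Y)\leq N\omega(Y).$$
We shall reach a contradiction by finding $Y$ for which $\omega(Y)$ and $\omega(\cK\setminus TY)$ are both arbitrarily small.

Let $X_p=\{\xi\in\ZZ_p^n:F(\xi)=0\}$. We may assume that $\cK=\cK_S\times\prod_{p\notin S}X_p$, where $\cK_S$ is compact and $S$ is a large finite set of places. We take $S$ to contain $\infty$, $2$, and all primes of bad reduction for $F$, $W$ and, in the degenerate case, the basis $h,w$. For $p\notin S$ let $\PP_p$ be $\omega_p$ normalised to be a probability measure on $X_p$. Let $T_W(\ZZ_p)$ be the stabiliser of $\ZZ_p^n$ in $T_W(\QQ_p)$.

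By Hensel's lemma each non-trivial zero of $F$ modulo $p$ carries $\omega_p$-measure $p^{1-n}$, while $\PP_p(pX_p)=p^{2-n}$. Modulo $p$, the form $F$ has rank at least $3$ on every hyperplane and is non-zero on every subspace of codimension two. A form of rank at least $3$ in $m$ variables has $p^{m-1}(1+O(1/p))$ zeros, and a non-zero form has at most $2p^{m-1}$. So, for linear forms $k,k'$ that are independent modulo $p$,
\begin{equation}\label{eq:local}
\PP_p(p\mid k)=p^{-1}+O(p^{-2}),\qquad\PP_p(p\mid k\text{ and }p\mid k')=O(p^{-2}).
\end{equation}

We next define a set $\mathcal P$ of primes outside $S$, and subsets $Z_p\subset X_p$ for $p\in\mathcal P$, with complements $Y_p=X_p\setminus Z_p$.

If $W$ is non-degenerate, let $\mathcal P$ consist of the $p\notin S$ for which $W\otimes\QQ_p$ is isotropic. Choose isotropic vectors $h,h'$ in $(W\otimes\QQ_p)\cap\ZZ_p^n$ with $B(h,h')=1$, and put $k=B(\xi,h)$, $k'=B(\xi,h')$. The elements of $T_W(\QQ_p)$ are the maps $\gamma_t:(k,k')\mapsto(k/t,tk')$, $t\in\QQ_p^\times$. Let $Z_p=\{p\mid k,\ p\nmid k'\}$. Then $\gamma_pZ_p\subseteq Y_p$.

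If $W$ is degenerate, let $\mathcal P$ consist of all $p\notin S$, put $k=B(\xi,h)$, $k'=B(\xi,w)$, and let
$$Z_p=\{p\mid k,\ \ k'\bmod p\in\{1,\dots,(p-1)/2\}\}.$$
The map \eqref{eq:eichler} sends $(k,k')$ to $(k,k'+tF(w)k)$. If $k\neq0$, the choice $t=-2k'/(F(w)k)$ sends $\xi$ to $\xi-2k'w/F(w)$. This point lies in $Y_p$ when $\xi\in Z_p$.

In both cases $Y_p$ is invariant under $T_W(\ZZ_p)$, and almost every point of $X_p$ can be moved into $Y_p$ by $T_W(\QQ_p)$. By \eqref{eq:local} and the symmetry $\xi\mapsto-\xi$, we have $\PP_p(Z_p)=c/p+O(p^{-2})$ with $c=1$ or $c=1/2$. Moreover $\sum_{p\in\mathcal P}1/p=\infty$. For large $R$ put
$$Y^R=\prod_{p\in\mathcal P,\ p\leq R}Y_p\ \times\prod_{\text{other }p\notin S}X_p .$$

Suppose first that $T_W$ is the additive group or an anisotropic torus. Then $T_W(\Ad)/T$ is compact. So, if $S$ was chosen large enough, there is a compact set $\Omega=\Omega_S\times\prod_{p\notin S}T_W(\ZZ_p)$ with $T_W(\Ad)=\Omega^{-1}T$. For almost every $\xi\in\cK$ there is $t\in T_W(\Ad)$ with $t\xi\in\cK_S\times Y^R$. Writing $t=\kappa^{-1}\gamma$ with $\kappa\in\Omega$ and $\gamma\in T$, we find that
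$$\gamma\xi=\kappa t\xi\in Y:=\Omega_S\cK_S\times Y^R.$$
Since $\omega(Y)\to0$ as $R\to\infty$, this case is complete.

Suppose now that $T_W$ is a split torus. Then $h,h'$ may be chosen rational and independent of $p$, and $\mathcal P$ contains all $p\notin S$. For $\xi\in\cK$ let $d=d(\xi)$ be the product of the primes $p\leq R$ in $\mathcal P$ with $\xi_p\in Z_p$. The component of $\gamma_d\xi$ outside $S$ lies in $Y^R$. Let $\nu(\xi)$ be the number of $p\leq R$ in $\mathcal P$ with $p\mid k'(\xi_p)$. Then $\nu(\gamma_d\xi)$ counts those $p$ with $p\mid k(\xi_p)k'(\xi_p)$.

On $\cK$, by \eqref{eq:local}, the mean of $\log d$ is $O(\log R)$. The function $\nu(\gamma_d\xi)$ is a sum of independent indicator variables, with mean $2\log\log R+O(1)$. By the inequalities of Markov and Chebyshev, for any $C\geq1$ we have
$$d\leq R^C\qquad\text{and}\qquad\nu(\gamma_d\xi)\geq\tfrac32\log\log R$$
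outside a subset of $\cK$ of measure $O(1/C+1/\log\log R)$. For the remaining $\xi$, the point $\gamma_d\xi$ lies in
$$Y:=\cK_S'\times\{\eta\in Y^R:\nu(\eta)\geq\tfrac32\log\log R\}.$$
Here $\cK'_S$ is the union of the images of $\cK_S$ under all $(\gamma_{t_v})_{v\in S}$ with $1\leq t_\infty\leq R^C$ and $t_p\in\ZZ_p^\times$. It is covered by $O(C\log R)$ translates of a fixed compact set, so it has measure $O(C\log R)$. The set $Y^R$ has measure $O(1/\log R)$. Conditionally on $Y^R$, the function $\nu$ is a sum of independent indicator variables with mean only $\log\log R+O(1)$. Chebyshev's inequality therefore gives $\omega(Y)\ll C/\log\log R$. It remains to take $C$ large and then $R$ large.
\end{proof}

\subsection{An orthogonality criterion}
Let $\cU$ be an ultrafilter on $[1,\infty)$ tending to infinity, and let $\Psi,\Phi$ be families. By \eqref{eq:count} and the duality between $L^1$ and $L^\infty$, there is a unique $[\Psi,\Phi]\in L^\infty(X,\omega)$, bounded by $1$, such that
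$$\lim_{P\to\cU}P^{2-n}\sum_{x\in\cC}\phi_P(x)\Psi_P(x)\overline{\Phi_P(x)}=\int_X\phi\,[\Psi,\Phi]\,d\omega$$
for all test functions $\phi$. Thus $\Psi\perp\Phi$ if and only if $[\Psi,\Phi]=0$ for every $\cU$. The invariance of $\omega$ gives
\begin{equation}\label{eq:equiv}
[\gamma\Psi,\gamma\Phi](\xi)=[\Psi,\Phi](\gamma^{-1}\xi)\qquad(\gamma\in\mathrm O_F(\QQ)).
\end{equation}
Each argument below involves only countably many families. After discarding an $\mathrm O_F(\QQ)$-invariant null set, we may therefore assume that \eqref{eq:equiv} holds pointwise, and that $[\cdot,\cdot](\xi)$ is a positive semi-definite Hermitian form on their span for every $\xi$.

\begin{lemma}\label{lem:bessel}
Let $W$ be admissible and let $T=T_W(\QQ)$.
\begin{enumerate}
\item[(i)] If $\sum_{\gamma\in T}|[\Psi,\gamma\Psi]|^2$ is essentially bounded for every $\cU$, then $\Psi\perp W^\perp$. In particular, this holds if $\Psi\perp\gamma\Psi$ for all but finitely many $\gamma\in T$.
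\item[(ii)] Suppose that $\Phi$ depends on $W^\perp$, and that $\Psi_i\perp\gamma\Psi_j$ for all $i\neq j$ and all $\gamma\in T\setminus\{1\}$. Then $\sum_j|[\Psi_j,\Phi]|^2\leq1$ almost everywhere.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let the sum be at most $C$, and let $\Phi$ depend on $W^\perp$. Suppose that $|[\Psi,\Phi]|\geq\ve>0$ on a set $D$ of positive measure. By Lemma \ref{lem:rec} there is $\xi\in D$ such that, for any $N$, there are distinct $\gamma_1,\dots,\gamma_N\in T$ with $\gamma_j^{-1}\xi\in D$. Since $\Phi$ is $T$-invariant, \eqref{eq:equiv} gives $|[\gamma_j\Psi,\Phi](\xi)|\geq\ve$. With suitable $c_j$ of modulus one, two applications of the Cauchy--Schwarz inequality give
$$N^2\ve^2\leq\Big|\Big[\sum_jc_j\gamma_j\Psi,\Phi\Big](\xi)\Big|^2\leq\sum_{i,j}\big|[\Psi,\gamma_i^{-1}\gamma_j\Psi](\gamma_i^{-1}\xi)\big|\leq N\sqrt{CN}.$$
This is false for large $N$.

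(ii) Otherwise there are $\lambda_1,\dots,\lambda_N\geq0$ with $\sum\lambda_j^2>1$, and a set $D$ of positive measure on which $|[\Psi_j,\Phi]|\geq\lambda_j$ for all $j\leq N$. Choose $\xi$ and $\gamma_1,\dots,\gamma_N$ as before. The families $\gamma_j\Psi_j$ are pairwise orthogonal for $[\cdot,\cdot](\xi)$, and $|[\gamma_j\Psi_j,\Phi](\xi)|\geq\lambda_j$. As all these families have norm at most $1$, this contradicts Bessel's inequality.
\end{proof}

\section{Exponential sum estimates}\label{sec:3}

In this section we treat families which depend on a non-degenerate plane. We write $e(t)=\exp(2\pi it)$, and $\sum^*_a$ for a sum over reduced residues modulo $q$. We use the classical bound
\begin{equation}\label{eq:weyl}
\sum_{m\equiv r\bmod N}w(m/P)e(\alpha dm^2)\ll P\big(q(1+P^2|z|)\big)^{-1/2}.
\end{equation}
Here $w\in C_c^\infty(\RR)$ and the integers $d\neq0$, $r$, $N$ are fixed, while $\alpha=a/q+z$ with $(a,q)=1$, $q\leq P$ and $|z|\leq1/(qP)$. To recall the proof, differencing bounds the square of the sum by $O(P\sum_{|h|\ll P}(1+P\|h\alpha\|)^{-2})$. If $|h-h'|\leq P/2$ and $\|(h-h')\alpha\|<1/(2P)$, then $q\mid h-h'$ and $|(h-h')z|<1/(2P)$. So each arc of length $1/P$ contains $h\alpha$ for $O(P/(q+qP^2|z|))$ values of $h$, and \eqref{eq:weyl} follows.

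\begin{lemma}\label{lem:sieve}
Let $Q$ be a non-singular integral binary quadratic form, let $C>0$ be fixed, and let $|c(y)|\leq1$. For $1\leq R\leq P^{1/4}$ we have
$$\sum_{R\leq q<2R}\ \sideset{}{^*}\sum_a\Big|\sum_{y\in\ZZ^2,\ |y|\leq CP}c(y)e(aQ(y)/q)\Big|\ll R^{5/4}P^2.$$
\end{lemma}
\begin{proof}
Let $\mathcal F$ be the set of the $O(R^2)$ fractions $a/q$ that occur, and put $g(\beta)=\sum_{|y|\leq CP}e(\beta Q(y))$. By duality and Schur's test, the sum of the squares of the inner sums is
$$\ll P^2\max_{\alpha\in\mathcal F}\sum_{\alpha'\in\mathcal F}|g(\alpha-\alpha')|.$$
By Cauchy--Schwarz it suffices to show that this maximum is $O(R^{1/2}P^2)$.

If $\beta$ has denominator $\den\beta=D\leq4R^2$, then splitting into residue classes and using the Gauss sum bound gives $g(\beta)\ll P^2/D+PD$. The second term contributes $O(PR^4)=O(P^2)$ in total.

Fix $\alpha=a/q$ and $q'$, and put $q_1=q/(q,q')$. If $\beta\in\alpha+\frac1{q'}\ZZ$, then $\den(q'\beta)=q_1$, so $\den\beta=q_1l$ with $l=(\den\beta,q')$. Two such $\beta$ with the same $l$ differ by an element of $\frac1l\ZZ$. Hence each divisor $l$ of $q'$ occurs for at most $l$ values of $\beta$ modulo $1$. Writing $\tau$ for the divisor function, we obtain
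$$\sum_{\alpha'\in\mathcal F}\frac1{\den(\alpha-\alpha')}\leq\sum_{q'<2R}\frac{\tau(q')(q,q')}q\ll R^{1/2}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:plane}
Let $\Pi\subset V$ be a non-degenerate plane, and let $\pi:V\to\Pi$ be the orthogonal projection. Let $\beta_P:\Pi\to\CC$ be bounded by $1$, and suppose that
\begin{equation}\label{eq:planehyp}
\sum_{y\in\Pi}\psi_P(y)\beta_P(y)=o(P^2)
\end{equation}
for every test function $\psi$ on $\Pi$. Then the family $(\beta_P\circ\pi)$ is negligible.
\end{lemma}
\begin{proof}
Take coordinates $y$ on $\Pi$, and coordinates $m_1,\dots,m_{n-2}$ with respect to an orthogonal basis of $\Pi^\perp$. By \eqref{eq:count} and approximation, it is enough to consider test functions of the form $\psi(y)\prod_j\psi_j(m_j)$, where each $\psi_j$ is a smooth real cut-off times the indicator function of a congruence class. After rescaling the coordinates, we may assume that they are integral on the support. Then $F$ is a rational multiple of an integral form $Q(y)+\sum_jd_jm_j^2$. The sum to be estimated is $\int_0^1S(\alpha)\Theta(\alpha)\,d\alpha$, where
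$$S(\alpha)=\sum_y\psi_P(y)\beta_P(y)e(\alpha Q(y)),\qquad\Theta(\alpha)=\prod_{j=1}^{n-2}\sum_m\psi_{j,P}(m)e(\alpha d_jm^2).$$
By Dirichlet's theorem, the arcs $\alpha=a/q+z$ with $q\leq P$ and $|z|\leq1/(qP)$ cover the circle. As $n-2\geq3$, on such an arc \eqref{eq:weyl} gives
$$\Theta(\alpha)\ll P^{n-2}q^{-3/2}(1+P^2|z|)^{-3/2}.$$

The integral of $|\Theta|^2$ over the arcs with $q>P^{1/4}$ is therefore $O(P^{2n-6-1/4})$. By the divisor bound,
$$\int_0^1|S(\alpha)|^2d\alpha\ll\#\{|y|,|y'|\ll P:Q(y)=Q(y')\}\ll_\ve P^{2+\ve}.$$
So these arcs contribute $O_\ve(P^{n-2-1/8+\ve})$.

For the other arcs write $z=t/P^2$. We apply Lemma \ref{lem:sieve} for each fixed $t$, absorbing $e(zQ(y))$ into $c(y)$. The arcs with $R\leq q<2R$, where $R\leq P^{1/4}$, contribute
$$\ll P^{n-2}R^{-1/4}\int_\RR(1+|t|)^{-3/2}dt\ll P^{n-2}R^{-1/4}.$$
Thus, for any $R_0$, the arcs with $R_0<q\leq P^{1/4}$ contribute $O(P^{n-2}R_0^{-1/4})$.

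Finally, for fixed $a/q$ and $t$, the factor $e((a/q+t/P^2)Q(y))$ can be absorbed into the test function. So $S(a/q+t/P^2)=o(P^2)$ by \eqref{eq:planehyp}. By dominated convergence in $t$, the arcs with $q\leq R_0$ contribute $o(P^{n-2})$. Letting $R_0\to\infty$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:base}
Let $b_1,\dots,b_4$ be weights, and let $v_1,\dots,v_4$ be pairwise linearly independent vectors in a non-degenerate plane $\Pi$.
\begin{enumerate}
\item[(i)] If $b_1$ is aperiodic, then $b_1[v_1]b_2[v_2]$ is negligible.
\item[(ii)] If $b_1$ is uniform, then $\prod_{j=1}^4b_j[v_j]$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
We check \eqref{eq:planehyp}. The linear forms $\ell_j(y)=B(v_j,y)$ on $\Pi$ are pairwise independent. In (i) we may assume by approximation that $\psi$ is a function of $\ell_1$ times a function of $\ell_2$. The sum then factorises, and the first factor is $o(P)$.

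In (ii) we may assume that $\psi$ is a function of $\ell_2$ times a function of $\ell_3$, and absorb these factors into $b_2$ and $b_3$. Use $\ell_1,\ell_2$ as coordinates, so that the sum runs over $\ZZ^2\cap(-P,P)^2$. Rescale $\ell_3,\ell_4$ to have integer coefficients, and reduce modulo a prime $N\asymp P$ large enough to prevent wrap-around. The generalised von Neumann inequality (see \cite{GT}) states that, for four pairwise independent forms on $(\ZZ/N\ZZ)^2$ and functions $g_j$ bounded by $1$,
$$\Big|\EE_y\prod_{j=1}^4g_j(\ell_j(y))\Big|\leq\|g_1\|_{U^3(\ZZ/N\ZZ)}.$$
Here $\EE$ denotes an average. In our case the right-hand side is $N^{-1/2}\|b_{1,P}\|_{U^3}=o(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:4}

We begin by separating one aperiodic weight from a subspace.

\begin{lemma}\label{lem:one}
Let $b$ be aperiodic, let $A\subset V$ be a subspace, and let $v\notin A$. Suppose that $F$ does not vanish on $U=A^\perp$. Suppose also that either $\dim U\geq3$, or $\dim U=2$ and $v$ is not an isotropic vector of $U$. Then $b[v]\perp A$. In particular, this holds whenever $v\notin A$ and $\dim A\leq2$.
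\end{lemma}
\begin{proof}
Assume first that $\dim A=1$. Then $U\cap v^\perp$ has dimension $n-2$, so it contains an anisotropic vector $w$. Choose $w'\in U\setminus v^\perp$ and put $W=\spn{w,w'}$. By Lemma \ref{lem:reg}, the Gram determinant $F(v)^2-B(v,\gamma v)^2$ of $v,\gamma v$ is non-zero for all but finitely many $\gamma\in T_W(\QQ)$. For these $\gamma$, Lemma \ref{lem:base}(i) gives $b[v]\perp b[\gamma v]$. By Lemma \ref{lem:bessel}(i), $b[v]\perp W^\perp$, and $W^\perp\supseteq A$.

In general, we choose an admissible plane $W\subseteq U$ such that $v\notin W^\perp$ and $v$ is not an isotropic vector of $W$. If $\dim U=2$, take $W=U$. Otherwise pick an anisotropic $w\in U\setminus v^\perp$, and a plane $W\subset U$ through $w$ which avoids $v$ unless $v\in\spn w$.

Suppose that $\gamma\in T_W(\QQ)\setminus\{1\}$ and $\gamma v=cv$. By \eqref{eq:kerim}, $c\neq1$ and $v\in W$. So $v$ is anisotropic and $c=-1$. Since $\gamma\mapsto\gamma v$ is injective, $v$ and $\gamma v$ are independent for all but at most two $\gamma$. The case already treated gives $b[v]\perp b[\gamma v]$ for these $\gamma$, and Lemma \ref{lem:bessel}(i) applies again.
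\end{proof}

\begin{lemma}\label{lem:few}
Let $v_1,\dots,v_k$ be linearly independent, where $1\leq k<n$, and let $b_1,\dots,b_k$ be aperiodic. If $K=\spn{v_1,\dots,v_k}^\perp$ is not spanned by one of the $v_i$, then $\prod_ib_i[v_i]$ is negligible.
\end{lemma}
\begin{proof}
Let $A_i=\spn{v_j:j\neq i}$. The spaces $U_i=A_i^\perp$ contain $K$, have dimension $\dim K+1$, and together span $V$. If $F$ vanished on all of them, then $K\neq0$ would be orthogonal to $V$. So $F$ does not vanish on some $U_i$. If $\dim U_i=2$ and $v_i$ is an isotropic vector of $U_i$, then $K=\spn{v_i}$, which is excluded. Hence Lemma \ref{lem:one} gives $b_i[v_i]\perp A_i$.
\end{proof}

In the next two lemmas, $b_1,b_2$ are aperiodic, $\Pi=\spn{v_1,v_2}$ is a plane, and $\Psi=b_1[v_1]b_2[v_2]$.

\begin{lemma}\label{lem:four}
If $g\in\mathrm O_F(\QQ)$ and $\Pi\cap g\Pi=0$, then $\Psi\perp g\Psi$.
\end{lemma}
\begin{proof}
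The four vectors $v_1,v_2,gv_1,gv_2$ are independent. Lemma \ref{lem:few} applies unless $n=5$ and one of them spans $K=(\Pi+g\Pi)^\perp$. By symmetry we may assume that $K=\spn{v_1}$. Then $v_1$ is orthogonal to $\Pi$ and to $gv_1$. So $gv_1$ is orthogonal to $g\Pi$ and to $v_1$. As $gv_1\notin K$, we have $B(gv_1,v_2)\neq0$.

It follows that $A=\spn{v_1,v_2,gv_1}$ contains the non-degenerate plane $\spn{v_2,gv_1}$, and so $\dim(A\cap A^\perp)\leq1$. Hence $F$ does not vanish on the plane $A^\perp$. Also $gv_2$ is not an isotropic vector of $A^\perp$, since $gv_2\notin K$. Lemma \ref{lem:one} now gives $b_2[gv_2]\perp A$.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $W$ be admissible, with $\Pi\cap W^\perp=0$. Suppose that $\Pi\cap W$ is zero, an anisotropic line, or one of the lines $\spn{v_1}$, $\spn{v_2}$. Then $\Psi\perp W^\perp$.
\end{lemma}
\begin{proof}
Let $T^*=T_W(\QQ)\setminus\{1\}$ and $E=\Pi+W$. For $\gamma\in T^*$, \eqref{eq:kerim} gives $(\gamma-1)\Pi=W$, and so $\Pi+\gamma\Pi=E$.

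If $\Pi\cap W=0$, then $\Pi\cap\gamma\Pi=0$, and Lemmas \ref{lem:four} and \ref{lem:bessel}(i) give the result.

If $\Pi\cap W$ is an isotropic line, say $\spn{v_2}$, then $\gamma v_2\in\Pi$. Since $\dim E=3$, we have $\gamma v_1\notin\Pi$. Lemma \ref{lem:one} gives $b_1[\gamma v_1]\perp\Pi$. Hence $\Psi\perp\gamma\Psi$, and Lemma \ref{lem:bessel}(i) applies.

It remains to consider $\Pi\cap W=\spn w$ with $w$ anisotropic. Now $\Pi$ and $\gamma\Pi$ are never transversal, and we use a second group to separate the planes $\gamma\Pi$ from one another. We claim that
\begin{equation}\label{eq:triple}
\Pi\cap\gamma\Pi\cap\gamma'\Pi=0\qquad\text{for distinct }\gamma,\gamma'\in T^*.
\end{equation}
Indeed, let $m\neq0$ lie in $\Pi\cap\gamma\Pi$. Then $\gamma^{-1}m-m$ is a non-zero element of $\Pi\cap W$, say $cw$. The equation $F(m+cw)=F(m)$ forces $c=-2B(m,w)/F(w)$. So $m$ determines $\gamma^{-1}m$, and hence $\gamma$. This proves \eqref{eq:triple}.

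Fix $z\in E\setminus\Pi$. The pairing between $\Pi$ and $W$ is perfect, so $\Pi^\perp\cap W=0$ and $\dim(\Pi^\perp\cap E)\leq1$. The space $\Pi^\perp$ has dimension $n-2\geq3$ and is not orthogonal to $z$. We can therefore choose an admissible plane $W'\subset\Pi^\perp$ with $W'\cap E=0$ and $z\notin W'^\perp$.

Let $\delta\in T_{W'}(\QQ)\setminus\{1\}$. Then $\delta$ fixes $\Pi$ pointwise, and $\delta z-z$ is a non-zero element of $W'$. Thus $E\cap\delta E=\Pi$. For distinct $\gamma,\gamma'\in T^*$, the space $\gamma\Pi\cap\delta\gamma'\Pi$ lies in $E\cap\delta E$, so it is fixed pointwise by $\delta$. Hence it lies in $\Pi\cap\gamma\Pi\cap\gamma'\Pi=0$. By Lemma \ref{lem:four}, $\gamma\Psi\perp\delta\gamma'\Psi$.

We now apply Lemma \ref{lem:bessel}(ii) to the plane $W'$, with $\Phi=\Psi$ and the families $\gamma\Psi$, $\gamma\in T^*$. It gives
$$\sum_{\gamma\in T^*}|[\gamma\Psi,\Psi]|^2\leq1$$
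almost everywhere, for every $\cU$. Lemma \ref{lem:bessel}(i), applied to $W$, completes the proof.
\end{proof}

From now on $e_1,\dots,e_n$ is the standard basis and $v_i=L^{-1}e_i$, so that $B(v_i,x)=x_i$. For $i\neq j$ put
$$W_{ij}=\spn{e_i,e_j},\qquad\Pi_{ij}=\spn{v_i,v_j},\qquad D_{ij}=W_{ij}\cap\Pi_{ij}.$$
Then $W_{ij}^\perp=\spn{v_l:l\neq i,j}$, and $D_{ij}$ consists of the vectors of $W_{ij}$ orthogonal to all $e_l$ with $l\neq i,j$. Call $\{i,j\}$ \emph{good} if $W_{ij}$ is admissible and $D_{ij}$ is zero, an anisotropic line, or one of $\spn{v_i}$, $\spn{v_j}$.

\begin{lemma}\label{lem:class}
If no pair is good, then either $F$ is diagonal, or $n$ is even and, after permuting the variables, $F=\sum_{i\leq n/2}c_ix_{2i-1}x_{2i}$.
\end{lemma}
\begin{proof}
If $D_{ij}=\spn{e_i}$ is isotropic, then $e_i=\sum_lL_{il}v_l=L_{ij}v_j$, and so $D_{ij}=\spn{v_j}$. Hence, whenever $W_{ij}$ is admissible, either $D_{ij}=W_{ij}$, or $D_{ij}$ is spanned by an isotropic vector $e_j+\beta e_i$ with $\beta\neq0$. We show that the second alternative cannot occur.

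Suppose that it occurs for $\{1,2\}$, with $D_{12}=\spn w$ and $w=e_2+\beta e_1$. As $D_{12}\neq W_{12}$, we may assume that $(L_{13},L_{23})\neq(0,0)$. Since $L_{23}+\beta L_{13}=B(w,e_3)=0$, both entries are non-zero. Thus $W_{13}$ is admissible and $D_{13}\neq W_{13}$. So $D_{13}$ is spanned by an isotropic vector $w'=e_3+\beta'e_1$ with $\beta'\neq0$. We have
$$B(w,w')=\beta'B(w,e_1)=\beta B(w',e_1).$$
This number is non-zero, since otherwise $w$ would be orthogonal to the basis $e_1,w,e_3,\dots,e_n$. The vector $w''=\beta'w-\beta w'$ lies in $W_{23}$, and it is orthogonal to $e_1$ and to every $e_l$ with $l\geq4$. So $w''\in D_{23}$, and $F(w'')=-2\beta\beta'B(w,w')\neq0$. As $L_{13}\neq0$, we have $D_{23}\neq W_{23}$. Hence $\{2,3\}$ is good, a contradiction.

Therefore every admissible $W_{ij}$ is orthogonal to all the other $e_l$. If some $L_{ii}\neq0$, this applies to every pair containing $i$, and $L$ is diagonal. Otherwise the diagonal of $L$ vanishes and each row has exactly one non-zero entry.
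\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The weights are supported on $\ZZ\cap(-P,P)$, so it suffices to show that $\prod_ia_i[v_i]$ is negligible.

\smallskip\emph{Step 1: diagonal forms.} Here $W=W_{12}=\Pi_{12}$ is non-degenerate and $v_1,v_2$ are anisotropic. A line contains at most two vectors on which $F$ takes a given non-zero value. So $v_1,v_2,\gamma v_1,\gamma v_2$ are pairwise independent for all but finitely many $\gamma\in T_W(\QQ)$. By Lemmas \ref{lem:base}(ii) and \ref{lem:bessel}(i), $a_1[v_1]a_2[v_2]\perp W^\perp$. The remaining factors depend on $W^\perp$, so we are done. From now on $F$ is not diagonal.

\smallskip\emph{Step 2: aperiodic weights.} We show that $\prod_{i\in I}a_i[v_i]$ is negligible whenever $I\subseteq\{1,\dots,n\}$ is non-empty and all $a_i$, $i\in I$, are aperiodic. In this step we may permute the indices freely.

Suppose that $|I|<n$. Lemma \ref{lem:few} applies unless, after a permutation, $I=\{1,\dots,n-1\}$ and $\spn{v_1}=\spn{e_n}$. In that case $e_n^\perp=\spn{e_2,\dots,e_n}$, and $F$ is non-degenerate on $\spn{e_2,\dots,e_{n-1}}$. Choose distinct $i,j\in\{2,\dots,n-1\}$ with $W_{ij}$ admissible, and put
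$$W=\spn{e_i+se_n,\ e_j+te_n}.$$
For all $s,t\in\QQ$ this plane is isometric to $W_{ij}$, satisfies $\Pi_{ij}\cap W^\perp=0$, and is orthogonal to $v_l$ for $l\in I\setminus\{i,j\}$. Since $B(e_1,e_n)\neq0$, we can choose $s,t$ so that $W\cap e_1^\perp$ is an anisotropic line. As $\Pi_{ij}\subset e_1^\perp$, the space $\Pi_{ij}\cap W$ is either this line or zero. Lemma \ref{lem:pair} gives the claim.

Suppose that $|I|=n$. If there is a good pair, Lemma \ref{lem:pair} gives the claim. Otherwise, by Lemma \ref{lem:class}, we may assume that $n\geq6$ and $F=\sum c_ix_{2i-1}x_{2i}$. Put
$$W=\spn{e_1,e_2+e_3},\qquad A=\spn{v_1,v_2,v_3}=\spn{e_1,e_2,e_4},\qquad\Psi=a_1[v_1]a_2[v_2]a_3[v_3].$$
The plane $W$ is non-degenerate, and $v_4,\dots,v_n\in W^\perp$. Let $\gamma\in T_W(\QQ)\setminus\{1\}$. It preserves the isotropic line $\spn{e_1}=\spn{v_2}$. Since $v_3\in e_1^\perp$, we have $\gamma v_3-v_3\in W\cap e_1^\perp=\spn{e_1}$. Thus $\gamma v_2,\gamma v_3\in A$. But $(\gamma-1)A=W\not\subset A$, and so $\gamma v_1\notin A$. The space $A^\perp=\spn{e_4,\dots,e_n}$ has dimension at least $3$, and $F$ does not vanish on it. Lemma \ref{lem:one} gives $a_1[\gamma v_1]\perp A$, whence $\Psi\perp\gamma\Psi$. By Lemma \ref{lem:bessel}(i), $\Psi\perp W^\perp$, as required.

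\smallskip\emph{Step 3: arbitrary weights.} Let $1\in I$ and let $a_1$ be aperiodic. We show that $\prod_{i\in I}a_i[v_i]$ is negligible, by induction on the number of $i\in I$ for which $a_i$ is not aperiodic. Step 2 is the base case. Otherwise let $j$ be such an index, and put $\Phi=\prod_{i\in I\setminus\{j\}}a_i[v_i]$. This family is negligible by the inductive hypothesis. Fix a test function $\phi$.

For an integer $\nu\geq1$, partition $\ZZ\cap(-P,P)$ into cells according to the residue of $m$ modulo $\nu!$ and the value of $\lfloor\nu m/P\rfloor$. For fixed $\nu$, the negligibility of $\Phi$ gives
\begin{equation}\label{eq:cells}
\sum_{\text{cells }c}\ \Big|\sum_{x\in\cC,\ x_j\in c}\phi_P(x)\Phi_P(x)\Big|=o(P^{n-2}).
\end{equation}
Hence \eqref{eq:cells} also holds with $\nu=\nu(P)$, for some $\nu(P)$ tending to infinity sufficiently slowly. Let $a'$ be the weight obtained by averaging $a_{j,P}$ over each of these cells. By \eqref{eq:cells}, the sum of $\phi_P\cdot(a'[v_j]\Phi)_P$ over $\cC$ is $o(P^{n-2})$.

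The weight $a''=(a_j-a')/2$ has sum zero on every cell. Once $\nu(P)\geq q$, its sum over a residue class modulo $q$ in any interval is $O(P/\nu(P)+1)$. So $a''$ is aperiodic, and $a''[v_j]\Phi$ is negligible by the inductive hypothesis. Since $a_j=a'+2a''$, the induction is complete.
\end{proof}

\begin{remark}\label{rk:sharp}
The hypotheses of Theorem \ref{thm:2} cannot be dropped. If $F$ is diagonal, the weights $e(\sqrt2L_{ii}m^2)$ are aperiodic, but their product equals $1$ on the quadric.

Next let $\lambda$ be the Liouville function, extended evenly with $\lambda(0)=0$. Its truncations form a uniform weight, by \cite{GT}. Theorem \ref{thm:2} therefore gives
$$\sum_{|x|<P,\ F(x)=0}\lambda(x_1)\cdots\lambda(x_n)=o(P^{n-2})$$
for every non-singular $F$ in $n\geq5$ variables. On the other hand, away from the coordinate hyperplanes, $\lambda(x_1)\cdots\lambda(x_4)=1$ on $x_1x_2=x_3x_4$, and $\lambda(x_1)\lambda(x_2)=1$ on $x_1x_2=x_3^2$. Both quadrics have $\asymp P^{n-2}\log P$ such points. So Theorem \ref{thm:2} fails for $n=4$ and $n=3$, even after normalising by $N_F(P)$. An extension of Theorem \ref{thm:1} to all isotropic forms in three or four variables would have to use more about horocycle orbits than their uniformity.
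\end{remark}

\section{Proof of Theorem \ref{thm:1}}\label{sec:5}

It remains to check that horocycle orbits give uniform weights. The argument is the usual comparison of global and local Gowers norms; compare \cite{HK}. Let $M_0=\SLR/\Gamma_0$, where $\Gamma_0$ is any lattice, and let $\mu_0$ be its invariant probability measure. Recall that the time-one map $\sigma=u_0(1)$ is mixing for $\mu_0$.

\begin{lemma}\label{lem:horo}
Let $y\in M_0$ be non-periodic. Let $g$ be continuous on $M_0$, with $|g|\leq1$ and $\int g\,d\mu_0=0$. Then the weight given by $b_P(m)=g(\sigma^my)$ for integers $|m|<P$ is uniform.
\end{lemma}
\begin{proof}
By \cite{DS}, the orbit $u_0(t)y$, $|t|<P$, equidistributes for $\mu_0$. Hence any vague limit $\rho$ of the measures $\frac1{2P}\sum_{|m|<P}\delta_{\sigma^my}$ is $\sigma$-invariant and satisfies $\int_0^1u_0(t)_*\rho\,dt=\mu_0$. So $\rho$ is a probability measure, and $\rho=\mu_0$ because $\mu_0$ is ergodic for $\sigma$. Thus
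\begin{equation}\label{eq:generic}
\frac1{2P}\sum_{|m|<P}g_0(\sigma^my)\longrightarrow\int g_0\,d\mu_0
\end{equation}
for every bounded continuous function $g_0$.

Fix positive integers $H_1,H_2,H_3$. In the sum defining $\|b_P\|_{U^3}^8$, replace $(m,h)$ by $(m+k_1+k_2+k_3,\ h-k)$, and average over $1\leq k_i\leq H_i$. The argument indexed by $\iota$ becomes $m+\iota\cdot h+\sum_{i:\iota_i=0}k_i$. For $\iota\neq0$ this is independent of at least one $k_i$. Three applications of Cauchy--Schwarz therefore bound the average over $k$, for each $(m,h)$, by $\mathcal N(m)^{1/8}$, where
$$\mathcal N(m)=\EE_{k^{(0)},k^{(1)}}\prod_{\iota\in\{0,1\}^3}J^{|\iota|}b_P\big(m+k_1^{(\iota_1)}+k_2^{(\iota_2)}+k_3^{(\iota_3)}\big)\geq0 .$$
Only $|m|,|h|\ll P$ contribute when $P$ is large. By H\"older's inequality and \eqref{eq:generic},
$$\limsup_{P\to\infty}P^{-4}\|b_P\|_{U^3}^8\ll\Big(\EE_{k^{(0)},k^{(1)}}\int\prod_{\iota}J^{|\iota|}g\circ\sigma^{k_1^{(\iota_1)}+k_2^{(\iota_2)}+k_3^{(\iota_3)}}d\mu_0\Big)^{1/8},$$
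with an absolute implied constant. For any bounded $g_0$ and $p\geq1$, mixing gives
$$\lim_{H\to\infty}\EE_{1\leq k,k'\leq H}\Big|\int g_0\circ\sigma^k\ \overline{g_0\circ\sigma^{k'}}\,d\mu_0\Big|^p=\Big|\int g_0\,d\mu_0\Big|^{2p}.$$
We apply this with $p=1,2,4$, letting $H_3$, $H_2$ and $H_1$ tend to infinity in that order. The upper limit above is then $\ll|\int g\,d\mu_0|=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
First let $f=f_1\otimes\dots\otimes f_n$ with $f_i\in C_c(M_i)$. Write each $f_i$ as its mean plus a bounded continuous function of mean zero, and expand the product. The constant term is $\int f\,d\mu$. Every other term is a product with at least one factor of mean zero. After scaling, that factor gives a uniform weight by Lemma \ref{lem:horo}. Relabelling the variables, we deduce from Theorem \ref{thm:2} that each such term contributes $o(P^{n-2})$ to the sum. By \eqref{eq:NF}, the theorem holds for $f$.

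By the Stone--Weierstrass theorem, it then holds for all $f\in C_c(M)$. The limit $\mu$ is a probability measure, so no mass escapes, and the theorem holds for every bounded continuous $f$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} K. Andritsch, Density of almost squares of horospherical orbits in non-uniform quotients of $\mathrm{SL}_2(\RR)\times\mathrm{SL}_2(\RR)$, arXiv:2609.24752.

\bibitem{Birch} B. J. Birch, Forms in many variables, \emph{Proc. Roy. Soc. London Ser. A} 265 (1961/62), 245--263.

\bibitem{Bou} J. Bourgain, On $\Lambda(p)$-subsets of squares, \emph{Israel J. Math.} 67 (1989), 291--311.

\bibitem{BSZ} J. Bourgain, P. Sarnak and T. Ziegler, Disjointness of Moebius from horocycle flows, in \emph{From Fourier analysis and number theory to Radon transforms and geometry}, Springer, 2013, 67--83.

\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, Forms in many variables and differing degrees, \emph{J. Eur. Math. Soc.} 19 (2017), 357--394; arXiv:1403.5937.

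\bibitem{DS} S. G. Dani and J. Smillie, Uniform distribution of horocycle orbits for Fuchsian groups, \emph{Duke Math. J.} 51 (1984), 185--194.

\bibitem{Erd} P. Erd\H os, An asymptotic inequality in the theory of numbers, \emph{Vestnik Leningrad. Univ.} 15 (1960), 41--49.

\bibitem{FFT} L. Flaminio, G. Forni and J. Tanis, Effective equidistribution of twisted horocycle flows and horocycle maps, \emph{Geom. Funct. Anal.} 26 (2016), 1359--1448.

\bibitem{FH} N. Frantzikinakis and B. Host, Higher order Fourier analysis of multiplicative functions and applications, \emph{J. Amer. Math. Soc.} 30 (2017), 67--157.

\bibitem{Fur} H. Furstenberg, The unique ergodicity of the horocycle flow, in \emph{Recent advances in topological dynamics}, Lecture Notes in Math. 318, Springer, 1973, 95--115.

\bibitem{Green} B. Green, Quadratic forms in 8 prime variables, arXiv:2108.10401.

\bibitem{GT} B. Green and T. Tao, Linear equations in primes, \emph{Ann. of Math.} 171 (2010), 1753--1850.

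\bibitem{GSS} R. Guria, P. Sharma and S. Singh, On quadric surfaces weighted by arbitrary coefficients, arXiv:2610.12944.

\bibitem{HK} B. Host and B. Kra, Uniformity seminorms on $\ell^\infty$ and applications, \emph{J. Anal. Math.} 108 (2009), 219--276.

\bibitem{Kat} I. K\'atai, A remark on a theorem of H. Daboussi, \emph{Acta Math. Hungar.} 47 (1986), 223--225.

\bibitem{Kow} A. Kowalska, Counting solutions to quadratic forms in eight prime variables of off-diagonal rank 3, arXiv:2608.30920.

\bibitem{Liu} J. Liu, Integral points on quadrics with prime coordinates, \emph{Monatsh. Math.} 164 (2011), 439--465.

\bibitem{Mar} G. Margulis, Problems and conjectures in rigidity theory, in \emph{Mathematics: frontiers and perspectives}, Amer. Math. Soc., 2000, 161--174.

\bibitem{PTZZ} Z. Pei, M. Tan, W. Zhang and L. Zhao, Translation invariant quadratic forms in 8 variables and dense sets of primes, arXiv:2610.01091.

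\bibitem{Shah} N. A. Shah, Limit distributions of polynomial trajectories on homogeneous spaces, \emph{Duke Math. J.} 75 (1994), 711--732.

\bibitem{TV} J. Tanis and P. Vishe, Uniform bounds for period integrals and sparse equidistribution, \emph{Int. Math. Res. Not.} (2015), 13728--13756.

\bibitem{Ubis} A. Ubis, Effective equidistribution of translates of large submanifolds in semisimple homogeneous spaces, \emph{Int. Math. Res. Not.} (2017), 5629--5666.

\bibitem{Ven} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, \emph{Ann. of Math.} 172 (2010), 989--1094.

\bibitem{Vishe} P. Vishe, A sparse equidistribution result for $(\SLR/\Gamma_0)^n$, \emph{Trans. Amer. Math. Soc.} 375 (2022), 669--694; arXiv:2006.08462.

\bibitem{Zhao} L. Zhao, The quadratic form in nine prime variables, \emph{Nagoya Math. J.} 223 (2016), 21--65.

\end{thebibliography}

\end{document}
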